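\documentclass[12pt,letterpaper,oneside]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks,citecolor=blue,linkcolor=red]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{introthm}{Theorem}
\newtheorem{introcor}[introthm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\T}{\mathcal{T}(S)}
\newcommand{\ep}{\epsilon}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Mod}{Mod}

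\begin{document}

\title{Negatively curved surface bundles over surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $g\ge 2$, we construct a bundle over a closed surface, with fiber a closed surface of genus $g$, whose total space has a Riemannian metric of negative sectional curvature. Even the curvature operator is negative definite. The monodromy is therefore a surface group whose orbits in Teichm\"uller space have bounded combinatorics. The metric is built from a family of flat cone spheres whose periods are linear functions on the hyperboloid.
\end{abstract}

\maketitle

\section{Introduction}

Let $S$ be a closed oriented surface of genus $g\ge2$, with Teichm\"uller space $\T$ and mapping class group $\Mod(S)$. Two thick points of $\T$ have \emph{bounded combinatorics} if their short markings have uniformly close projections to the curve graph of each proper subsurface. This condition singles out the directions in which $\T$ looks negatively curved. Geodesics joining such points are strongly contracting, both in the Teichm\"uller metric \cite{minsky,rafi} and, as Lenzhen, Rafi and Tao proved, in Thurston's Lipschitz metric \cite{LRT}.

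The periodic examples are the axes of pseudo-Anosov maps. For them the negative curvature is also visible on a closed manifold: by Thurston's theorem, the associated $S$--bundle over the circle is hyperbolic. This paper is about what happens when the circle is replaced by a closed surface.

There are several levels at which an $S$--bundle $M$ over a closed surface could be negatively curved. The weakest is that $\pi_1(M)$ contains no $\ZZ^2$. Kent and Leininger found the first such bundles, for $g\ge4$ \cite{KL}. The next is that $\pi_1(M)$ is Gromov hyperbolic, which amounts to convex cocompactness of the monodromy \cite{FM,ham}. (For hierarchical hyperbolicity of such groups, see \cite{DDLRS}.) Stronger still is that $M$ has a Riemannian metric of negative sectional curvature. Kent and Leininger record the existence of such a bundle as a question of D.~Fisher, and find it implicit in a 1993 paper of Reznikov \cite[Section 1.1.1]{KL}. Our main result answers this question.

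\begin{introthm}[Negatively curved bundles]\label{Thm:IntroMain}
For every $g\ge2$, there is an oriented bundle $\pi\colon M\to B$ over a closed hyperbolic surface, with fiber a closed surface of genus $g$, such that $M$ has a smooth Riemannian metric of negative sectional curvature.

More precisely, for every $\delta>0$, there is a metric on $M$ whose curvature operator is at most $-1+\delta$, whose fibers have diameter at most $\delta$, and for which $d\pi$ is $(1+\delta)$--bi-Lipschitz on the planes normal to the fibers.
\end{introthm}

These bundles are symplectic by \cite{thurston:symp}. Thus a closed symplectic $4$--manifold can have negative definite curvature operator. The theorem also has the following coarse consequence, which brings us back to $\T$.

\begin{introcor}[Bounded combinatorics]\label{Cor:IntroBounded}
The monodromy $\pi_1(B)\to\Mod(S)$ is injective, with convex cocompact image. Any two points in a given orbit have uniformly bounded combinatorics, and the Lipschitz geodesics between them are uniformly cobounded and strongly contracting.
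\end{introcor}

The metrics come from families of flat surfaces. Consider a family of Euclidean cone metrics on the sphere, parametrized by a hyperbolic surface $B$. We call it \emph{linear} if the vectors joining the cone points are linear functions of the parameter, viewed as a point of the hyperboloid in $\RR^{2,1}$ (see Definition~\ref{Def:Linear}). The following is the heart of the paper.

\begin{introthm}[Linear families give negative curvature]\label{Thm:IntroCurvature}
Suppose we are given a linear family of flat spheres over a closed oriented hyperbolic surface. Let $M$ be a finite cover of its total space, branched along the cone points, in which all cone angles exceed $2\pi$. Then $M$ has metrics with the properties listed in Theorem~\ref{Thm:IntroMain}.
\end{introthm}

To apply this we need one example.

\begin{introthm}[A closed linear family]\label{Thm:IntroFamily}
Over some closed oriented hyperbolic surface, there is a linear family of flat spheres with six cone points of angle $4\pi/3$.
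\end{introthm}

Our metrics are far from having constant curvature, since their sectional curvature along the fibers becomes very negative near the branch locus. We do not decide whether a surface bundle over a surface can be real hyperbolic. This is conjectured to be impossible \cite{reid}, and such a bundle is never complex hyperbolic \cite{kapovich}.

\subsection*{Summary of the proofs}

By work of Deligne--Mostow and Thurston, flat spheres with six equal cone angles are parametrized by a quotient of complex hyperbolic $3$--space with an arrangement of hyperplanes removed. Agol proposed looking for totally geodesic surfaces that avoid such an arrangement (see \cite[Section 4.3]{reid} and \cite[Section 1.1.2]{KL}). In Section~\ref{Sec:Family} we write down a totally real one. It misses the hyperplanes because of two congruences, one at each of the primes $2$ and $3$. This proves Theorem~\ref{Thm:IntroFamily}.

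For Theorem~\ref{Thm:IntroCurvature}, we make the fibers small. Near a totally geodesic plane with metric $g_B$, in normal coordinates $\ep z$, the metric of $\HH^4$ is
\[
  g_B+\ep^2\big(|dz|^2+|z|^2g_B\big)+O(\ep^4).
\]
We would like to use this formula with $z$ a flat coordinate on the fiber. The coefficient of $\ep^2$ depends on the choice of $z$. For a linear family, however, it changes only by an infinitesimal reparametrization (Lemma~\ref{Lem:Change}). The obstruction to gluing these coefficients is then a class in $H^2(B\times S^2)$ with values in the Killing fields of $B$, and this cohomology group is zero. In Section~\ref{Sec:Tensor} we obtain a global tensor $G$ in this way and smooth it along the branch locus.

In Section~\ref{Sec:Curvature} we show that the terms of order $\ep^4$ have a visible effect on just one entry of the curvature operator, namely the sectional curvature of the planes tangent to the fibers. Since the fibers have negative Euler characteristic, a conformal correction of order $\ep^4$ makes this entry negative.

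\subsection*{Analogues with geometric transitions}

A linear family can be thought of as a hyperbolic cone structure collapsed onto a plane. This is a codimension two version of Danciger's half-pipe geometry \cite{danciger}. In dimension three, hyperbolic cone structures on surface bundles have been regenerated from collapsed ones by Heusener, Porti and Su\'arez \cite{HPS} and by Kozai \cite{kozai}. An exact regeneration requires solving equations to all orders in $\ep$. Negative curvature is an open condition, and we need to solve only the first of them.

\subsection*{Analogues with Gromov--Thurston manifolds}

The smoothing of cone angles larger than $2\pi$ by convex warping functions is due to Gromov and Thurston \cite{GT}. They apply it to branched covers of hyperbolic manifolds. Here it is applied to branched covers of $B\times S^2$, which is hyperbolic only in the infinitesimal sense above.

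\section{Preliminaries}\label{Sec:Background}

\subsection*{Curvature and warped products}

We regard the curvature of a Riemannian manifold as a symmetric bilinear form $\calR$ on bivectors. It is normalized so that $\calR(X\wedge Y,X\wedge Y)$ is the sectional curvature when $X,Y$ are orthonormal. The \emph{curvature operator is at most $c$} if $\calR(\xi,\xi)\le c|\xi|^2$ for every bivector $\xi$. In that case all sectional curvatures are at most $c$.

Let $(U,g_B)$ be a surface of curvature $-1$, let $(D,\sigma)$ be a surface of curvature $K_\sigma$, and let $u$ be a smooth function on $D$. For small $t>0$, consider the warped product
\begin{equation}\label{Eq:Warped}
  (1+tu)\,g_B+t\sigma
\end{equation}
on $U\times D$, with warping function $\psi=\sqrt{1+tu}$. By the formulas of Bishop and O'Neill \cite{BO}, its curvature operator preserves the splitting
\[
  \Lambda^2TU\ \oplus\ (TU\otimes TD)\ \oplus\ \Lambda^2TD.
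\]
The first two blocks are $-(1+|d\psi|^2)/\psi^2$ and $-\mathrm{id}\otimes\Hess(\psi)/\psi$, computed with respect to $t\sigma$. The third is the curvature of $t\sigma$. On compact sets the three blocks are therefore
\begin{equation}\label{Eq:Blocks}
  -1+O(t),\qquad -\tfrac12\,\mathrm{id}\otimes\Hess_\sigma u+O(t),\qquad K_\sigma/t,
\end{equation}
where $\Hess_\sigma u$ is viewed as an endomorphism by means of $\sigma$.

\subsection*{Linear families}

Let $(B,g_B)$ be a closed oriented hyperbolic surface. A complex-valued function $\ell$ on an open subset of $B$ is \emph{linear} if
\[
  \Hess \ell=\ell\, g_B.
\]
The restriction to the hyperboloid of any real linear map $\RR^{2,1}\to\CC$ has this property.

Let $E=B\times S^2$, with projection $\pi\colon E\to B$. Let $Z$ be a union of disjoint smooth sections $Z_1,\dots,Z_k$, and fix numbers $a_j>0$. A \emph{regular chart} is a smooth complex function $z$ on an open subset of $E\smallsetminus Z$ such that $(\pi,z)$ is a diffeomorphism onto an open subset of $B\times\CC$. A \emph{cone chart} is a function $w$ with the same property, defined near a point of $Z_j$, whose zero set is $Z_j$. The local branches of $z=w^{a_j}$ are then regular charts.

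\begin{definition}\label{Def:Linear}
A \emph{linear family of flat spheres} over $B$, with cone angles $2\pi a_j$, is a collection of regular charts and cone charts covering $E$, containing the local branches of $w^{a_j}$ for each of its cone charts $w$, with the following property. Any two of its regular charts are locally related by
\[
  z'=\lambda z+\ell\circ\pi,
\]
where $\lambda$ is a constant of modulus one and $\ell$ is a linear function.
\end{definition}

If $z$ and $z'$ are branches coming from two cone charts at the same point of $Z_j$, then both tend to zero along $Z_j$, so $\ell=0$. Hence, near $Z_j$, two cone charts differ by a constant rotation.

\subsection*{Flat spheres with six cone points}

Set $\zeta=e^{2\pi i/3}$, $\calE=\ZZ[\zeta]$ and $\theta=1+2\zeta=\sqrt{-3}$. Equip $\CC^4$, with coordinates $(p,q,m,n)$, with the Hermitian form
\[
  h\big((p,q,m,n),(p',q',m',n')\big)=p\bar p'+q\bar q'+m\bar n'+n\bar m'.
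\]
The vector $(0,0,1,-\zeta)$ has norm one, so the unimodular lattice $\Lambda=(\calE^4,h)$ is isometric to the diagonal lattice $\langle1,1,1,-1\rangle$. A \emph{root} is a vector $r\in\Lambda$ with $h(r,r)=1$. Let
\[
  \Omega=\{v\in\CC^4 \mid h(v,v)<0 \text{ and } h(v,r)\ne0 \text{ for every root } r\},
\]
and let $\mathbb P\Omega$ be its projectivization.

Let $\calM$ be the space of tuples $\mathbf x=(x_1,\dots,x_6)$ of distinct points of the Riemann sphere with $x_1=0$, $x_2=1$ and $x_6=\infty$. The multivalued form
\[
  \omega_{\mathbf x}=\prod_{j=1}^5(x-x_j)^{-1/3}\,dx
\]
defines a flat metric $|\omega_{\mathbf x}|^2$ with cone angle $4\pi/3$ at each of the six points. A \emph{period} is the integral of a branch of $\omega_{\mathbf x}$ along a path that begins and ends in $\{x_1,\dots,x_6\}$ and otherwise avoids this set. Locally on $\calM$, the periods span a $4$--dimensional space of holomorphic functions. A basis of this space gives a multivalued map $P\colon\calM\to\CC^4$.

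The next theorem is due to Deligne and Mostow \cite{DM} and to Thurston \cite{thurston:shapes}. The description in terms of $\Lambda$ and its roots can be found in \cite{ACT}.

\begin{theorem}\label{Thm:Period}
For a suitable basis, $P$ takes values in $\Omega$ and its monodromy group $\Gamma$ has finite index in the unitary group of $\Lambda$. Each branch of the projectivization of $P$ is a local biholomorphism, and these branches induce an isomorphism $\calM\to\Gamma\backslash\mathbb P\Omega$.
\end{theorem}

\subsection*{Notations}

Functions and tensors on $B$ are identified with their pullbacks under $\pi$. A tangent vector is \emph{vertical} if it is tangent to a fiber. The small parameters $t$ and $\ep$ are always related by $t=\ep^2$. Estimates written with $O(\cdot)$ hold as $\ep\to0$, uniformly on compact sets, with all other data fixed.

\section{A linear family over a closed surface}\label{Sec:Family}

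In this section we prove Theorem~\ref{Thm:IntroFamily}. We first find a real subspace of $\CC^4$ all of whose negative vectors lie in $\Omega$.

\subsection*{A real form}

Define an antilinear map of $\CC^4$ by
\[
  \kappa(p,q,m,n)=\Big(\bar p+\tfrac{\theta}{2}\bar m,\ \ -\bar q-\tfrac12\bar m,\ \ \bar m,\ \ \bar n+\tfrac\theta2\bar p-\tfrac12\bar q+\zeta\bar m\Big).
\]
Using $\bar\theta=-\theta$, $\theta^2=-3$ and $\zeta+\bar\zeta=-1$, one finds that $\kappa^2=\mathrm{id}$. For $v=(p,q,m,n)$ and $v'=(p',q',m',n')$ we have
\[
  h(v,\kappa v')=pp'-qq'-\tfrac\theta2(pm'+mp')-\tfrac12(qm'+mq')+mn'+nm'+\bar\zeta mm',
\]
which is symmetric in $v$ and $v'$. Let $W$ be the fixed space of $\kappa$. It follows that $\CC^4=W\oplus iW$, and that $h$ restricts to a real symmetric form on $W$, necessarily of signature $(3,1)$. Set
\begin{equation}\label{Eq:Q}
  Q(v)=h(v,\kappa v)=p^2-q^2-\theta pm-qm+2mn+\bar\zeta m^2.
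\end{equation}
Although $\kappa$ does not preserve $\Lambda$, the quadratic form $Q$ maps $\Lambda$ into $\calE$.

\begin{proposition}\label{Prop:Avoid}
Every $v\in W$ with $h(v,v)<0$ belongs to $\Omega$.
\end{proposition}

\begin{proof}
Let $r=(p,q,m,n)$ be a root. In the field $\calE/\theta\calE\cong\mathbb F_3$, conjugation is trivial and $\zeta=1$. Therefore $h(r,r)\equiv p^2+q^2+2mn$, and \eqref{Eq:Q} gives
\[
  Q(r)\equiv h(r,r)+(q+m)^2=1+(q+m)^2 \pmod\theta.
\]
Since $-1$ is not a square in $\mathbb F_3$, the Eisenstein integer $Q(r)$ is nonzero. Hence $|Q(r)|\ge1$.

Write $r=a+ib$ with $a,b\in W$. Then
\[
  1=h(a,a)+h(b,b),\qquad Q(r)=h(a,a)-h(b,b)+2i\,h(a,b),
\]
and so
\begin{equation}\label{Eq:Gram}
  4\big(h(a,a)h(b,b)-h(a,b)^2\big)=1-|Q(r)|^2\le0.
\end{equation}
Suppose that $h(v,r)=0$. Then $a$ and $b$ lie in the orthogonal complement of $v$ in $W$, which is positive definite. By \eqref{Eq:Gram} and the Cauchy--Schwarz inequality, $a$ and $b$ are linearly dependent. So $r$ is a complex multiple of a vector of $W$, and $\kappa r=cr$ for some $c\in\CC$. As $\bar c=Q(r)\in\calE$, we conclude that $\kappa r\in\Lambda$.

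The second coordinate of $\kappa r$ now shows that $m\in2\calE$. Since $\theta\equiv1 \pmod 2$, the fourth coordinate shows that $p\equiv q\pmod 2$. But then
\[
  h(r,r)=|p|^2+|q|^2+m\bar n+\bar mn
\]
is even, which is a contradiction.
\end{proof}

\subsection*{The closed surface}

The vectors
\[
  f_1=\big(1,0,0,\tfrac\theta4\big),\qquad
  f_2=\big(0,\theta,0,\tfrac\theta4\big),\qquad
  f_3=\big(\tfrac\theta4,-\tfrac14,1,-\tfrac98+\tfrac\theta4\big)
\]
are fixed by $\kappa$. They are pairwise orthogonal, with norms $1$, $3$ and $-2$. Let $V\subset W$ be their real span, and let $\HH$ be one sheet of the hyperboloid $h(v,v)=-1$ in $V$. By Proposition~\ref{Prop:Avoid}, $\HH\subset\Omega$.

In an integer solution of $a^2+3b^2=2c^2$, reduction modulo $3$ shows that $a$ and $c$ are divisible by $3$, and then so is $b$. Thus the only rational solution is zero. By the compactness criterion for arithmetic groups \cite{BHC}, the orthogonal group of the lattice $\ZZ f_1\oplus\ZZ f_2\oplus\ZZ f_3$ is cocompact in $O(V)$.

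Extend its elements to $\CC^4$, complex linearly on $V\oplus iV$ and by the identity on the orthogonal complement. The $f_i$ have coordinates in $\QQ(\zeta)$, so the resulting unitary group preserves a lattice commensurable with $\Lambda$. A subgroup of finite index therefore lies in $\Gamma$. Choose such a subgroup $\Gamma_0$ which is torsion-free and preserves $\HH$ and its orientation. Then
\[
  B=\Gamma_0\backslash\HH
\]
is a closed oriented hyperbolic surface.

\begin{proof}[Proof of Theorem~\ref{Thm:IntroFamily}]
Theorem~\ref{Thm:Period} provides a $\Gamma$--invariant holomorphic map $v\mapsto\mathbf x(v)$ from $\Omega$ to $\calM$. Its restriction to $\HH$ descends to $B$. The graphs of the six maps $x_j\colon B\to S^2$ are disjoint sections $Z_j$ of $E=B\times S^2$.

Locally on $\Omega$, there are a branch of $P$ and a nowhere zero holomorphic function $c$ with $v=c(v)P(\mathbf x(v))$. Put
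\[
  \omega_v=c(v)\,\omega_{\mathbf x(v)}.
\]
Every period of $\omega_v$ is locally a complex linear function of $v$, and so restricts to a linear function on $\HH$. The equation $h(v,v)=|c(v)|^2h(P,P)$ shows that $|c|$ is independent of the branch and invariant under $\Gamma$. A holomorphic function of modulus one is locally constant. Hence a different choice of branches, or the replacement of $v$ by $\gamma v$ with $\gamma\in\Gamma_0$, multiplies $\omega_v$ by a constant of modulus one.

As regular charts on $E\smallsetminus Z$, we take the local determinations of
\[
  z(v,x)=\int_{x_j(v)}^{x}\omega_v .
\]
Changing the determination of $\omega_v$ multiplies $z$ by a constant of modulus one. Changing $j$ or the path of integration adds a period. Finally, if $y$ is a holomorphic coordinate on the sphere centered at $x_j(v)$, then the integral along a short path from $x_j(v)$ is $y^{2/3}$ times a smooth nowhere zero function. So $w=z^{3/2}$ is a cone chart. This is a linear family with $a_j=2/3$.
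\end{proof}

\section{A hyperbolic structure to first order}\label{Sec:Tensor}

Fix a linear family over $B$ and a branched cover $M\to E$ as in Theorem~\ref{Thm:IntroCurvature}. Our aim here is to construct the coefficient of $\ep^2$ in the metric on $M$.

\subsection*{Change of charts}

Let $\eta$ be a local section of $\pi^*TB$, and let $\nabla$ be the pullback of the Levi-Civita connection of $B$. Define a symmetric $2$--tensor $L\eta$ by
\[
  L\eta(X,X)=2\,g_B(\nabla_X\eta,\pi_*X).
\]
Equivalently, for the maps $\pi_t(p)=\exp_{\pi(p)}\big(t\eta(p)\big)$ into $B$, we have
\begin{equation}\label{Eq:Variation}
  \pi_t^*g_B=g_B+t\,L\eta+O(t^2).
\end{equation}
The tensor $L\eta$ vanishes on pairs of vertical vectors.

Suppose $L\eta=0$. Pairing a vertical vector with an arbitrary one shows that $\eta$ is locally constant along the fibers. So $\eta$ is locally a vector field on $B$, and the equation $L\eta=0$ says that it is a Killing field. The kernel of $L$ is thus the pullback of the local system $\calK$ of Killing fields on $B$, whose fiber is $\mathfrak{so}(2,1)$.

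To a regular chart $z$ we associate the tensor
\[
  G_z=|dz|^2+|z|^2g_B.
\]
Here $dz$ is the full differential on $E$. The next computation is the only place where the equation $\Hess\ell=\ell g_B$ is used.

\begin{lemma}\label{Lem:Change}
For any two regular charts $z,z'$ of the family, $G_{z'}-G_z$ is locally of the form $L\eta$.
\end{lemma}

\begin{proof}
Multiplying $z$ by a constant of modulus one does not change $G_z$, so we may assume $z'=z+\ell$. Let
\[
  \eta=\re\big[(\bar z+\tfrac12\bar\ell)\operatorname{grad}\ell\,\big].
\]
Since $\ell$ is linear, $\nabla_X\operatorname{grad}\ell=\ell\,\pi_*X$. Hence
\[
  L\eta=2\re(d\bar z\,d\ell)+|d\ell|^2+\big(2\re(\bar z\ell)+|\ell|^2\big)g_B=G_{z+\ell}-G_z. \qedhere
\]
\end{proof}

For a cone chart $w$ at $Z_j$, all branches $z=w^{a_j}$ give the same $G_z$. So do all cone charts near $Z_j$, as they differ by constant rotations. We denote this tensor, defined on a punctured neighborhood of $Z_j$, by $G_j$.

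\begin{proposition}\label{Prop:Glue}
There is a smooth symmetric $2$--tensor $G$ on $E\smallsetminus Z$ such that:
\begin{enumerate}
\item near each point of $E\smallsetminus Z$, we have $G=G_z+L\eta$ for a regular chart $z$ and a section $\eta$ of $\pi^*TB$;
\item near each point of $Z_j$, we have $G=G_j+L\eta$, where $\eta$ is a local vector field on $B$.
\end{enumerate}
\end{proposition}

\begin{proof}
Cover $E$ by finitely many small convex balls $U_\alpha$ for some Riemannian metric. If $U_\alpha$ meets $Z_j$, put $G_\alpha=G_j$. Otherwise put $G_\alpha=G_z$, where $z$ is a regular chart on $U_\alpha$, or a branch of $w^{a_j}$ on $U_\alpha$. We take the balls so small that those meeting different sections are disjoint.

By Lemma~\ref{Lem:Change}, there is an alternating cochain $(\eta_{\alpha\beta})$ of smooth sections of $\pi^*TB$ with
\begin{equation}\label{Eq:Overlap}
  G_\beta-G_\alpha=L\eta_{\alpha\beta}\quad\text{on }U_\alpha\cap U_\beta.
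\end{equation}
Indeed, if both balls meet $Z$, we take $\eta_{\alpha\beta}=0$. If not, the intersection is contractible and disjoint from $Z$, and we use the formula in the lemma.

The \v Cech coboundary of $(\eta_{\alpha\beta})$ is killed by $L$, so it represents a class in
\[
  H^2(B\times S^2;\pi^*\calK)\cong H^2(B;\calK)\oplus H^0(B;\calK).
\]
A closed hyperbolic surface has no Killing fields, so $H^0(B;\calK)=0$. The Killing form identifies $\calK$ with its dual, so $H^2(B;\calK)=0$ by Poincar\'e duality. We may therefore add Killing fields to the $\eta_{\alpha\beta}$ so that they form a cocycle. This does not affect \eqref{Eq:Overlap}.

Let $(\chi_\gamma)$ be a partition of unity subordinate to the cover, and set $\eta_\alpha=\sum_\gamma\chi_\gamma\eta_{\alpha\gamma}$. Then $\eta_\alpha-\eta_\beta=\eta_{\alpha\beta}$. By \eqref{Eq:Overlap}, the tensors $G_\alpha+L\eta_\alpha$ agree on overlaps. They define a tensor $G'$ satisfying (1).

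It remains to arrange (2). If $U_\alpha$ meets $Z_j$, let $\eta_\alpha^0$ be the local vector field on $B$ obtained by restricting $\eta_\alpha$ to $Z_j$. For two such balls, $\eta_\alpha-\eta_\beta$ is a Killing field, and in particular is constant along the fibers. Hence the germs of $\eta_\alpha-\eta_\alpha^0$ along $Z_j$ agree. Choose a global smooth section $\xi$ of $\pi^*TB$ having these germs along $Z$. Then $G=G'-L\xi$ satisfies both (1) and (2).
\end{proof}

\subsection*{Smoothing along the branch locus}

We now pass to $M$, and write $\pi$ also for its projection to $B$.

\begin{proposition}\label{Prop:Smooth}
Let $0<\delta<1/4$. There is a smooth symmetric $2$--tensor $G$ on $M$ with the following property. Every point has a product neighborhood $U\times D$, with $U\subset B$, on which
\begin{equation}\label{Eq:Local}
  G=u\,g_B+\sigma+L\eta .
\end{equation}
Here $\sigma$ is a Riemannian metric on $D$ and $u$ is a function on $D$, with
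\[
  K_\sigma\le0,\qquad \Hess_\sigma u\ge2(1-2\delta)\,\sigma.
\]
Moreover, either $\sigma$ is flat, or $\eta$ is a vector field on $U$.
\end{proposition}

\begin{proof}
Pull back the tensor of Proposition~\ref{Prop:Glue}. Away from the branch locus it has the form \eqref{Eq:Local}, with $\sigma=|dz|^2$ and $u=|z|^2$, so that $\Hess_\sigma u=2\sigma$.

Consider a component of the branch locus, with cone angle $2\pi a$, where $a>1$. Cone charts give polar coordinates $(\rho,\vartheta)$ on the nearby fibers, with $\rho=|z|$ and $\vartheta\in\RR/2\pi\ZZ$. These are well defined up to constant rotations. For some $s>0$, on the tube $\rho<2s$ we locally have
\[
  G=\rho^2g_B+d\rho^2+a^2\rho^2d\vartheta^2+L\eta,
\]
where $\eta$ is a vector field on an open subset of $B$.

Choose a smooth convex function $f$ on $[0,\infty)$ with $f(r)=r$ near $0$ and $f'(r)=a$ for $r\ge\delta s$. This is possible because $a>1$. For $r\ge\delta s$ we then have $f(r)=a(r-r_0)$, where $0<r_0<\delta s$. Next choose a smooth function $u$ such that $u'(0)=0$, $u''$ is constant near $0$, and
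\[
  u''\ge2(1-2\delta),\qquad u(r)=(r-r_0)^2\ \text{ for } r\ge s.
\]
This is possible because the required value of $\int_0^su''$ is $2(s-r_0)$, which exceeds $2(1-\delta)s$.

On the disk with polar coordinates $(r,\vartheta)$, the metric $\sigma=dr^2+f(r)^2d\vartheta^2$ and the function $u(r)$ are smooth. We have $K_\sigma=-f''/f\le0$. The eigenvalues of $\Hess_\sigma u$ are $u''$ and $u'f'/f$. Since $u'\ge2(1-2\delta)r$, and $rf'\ge f$ by convexity, both are at least $2(1-2\delta)$.

For $r\ge s$, the substitution $\rho=r-r_0$ turns $u\,g_B+\sigma+L\eta$ into the original tensor. The data $(u,\sigma)$ are invariant under rotations. We may therefore replace the tube $\rho\le s-r_0$ by the disk bundle $r\le s$ with the same transition rotations, carrying the tensor $u\,g_B+\sigma+L\eta$. This does not change the isomorphism type of the smooth bundle $M\to B$. Doing so for each component of the branch locus proves the proposition.
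\end{proof}

\section{Negative curvature and bounded combinatorics}\label{Sec:Curvature}

In this section we prove Theorem~\ref{Thm:IntroCurvature}, and deduce Theorem~\ref{Thm:IntroMain} and Corollary~\ref{Cor:IntroBounded}.

Let $G$ be the tensor of Proposition~\ref{Prop:Smooth}. Its restriction to the fibers is a Riemannian metric, equal to $\sigma$ in each chart \eqref{Eq:Local}, and we call it $\sigma$ globally. A family $g_t$ of symmetric $2$--tensors on an open subset of $M$ is \emph{admissible} if it is jointly smooth in the point and in $t$ near $0$, and
\[
  g_t=g_B+tG+O(t^2).
\]

Choose local $\sigma$--orthonormal vertical fields $Y_1,Y_2$. Choose local fields $X_1,X_2$ that are $G$--orthogonal to the fibers and project to an orthonormal frame on $B$. Set
\begin{equation}\label{Eq:Frame}
  e_1=X_1,\qquad e_2=X_2,\qquad e_3=Y_1/\ep,\qquad e_4=Y_2/\ep.
\end{equation}
For any admissible family, the Gram matrix of this frame is $I+O(\ep^2)$. In particular, on compact sets, $g_t$ is a Riemannian metric for small $t>0$. We record its curvature as the $6\times6$ matrix of $\calR$ in the basis $e_i\wedge e_j$. The diagonal entry corresponding to $e_3\wedge e_4$ is the \emph{vertical entry}.

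\subsection*{Terms of higher order}

\begin{lemma}\label{Lem:Compare}
The curvature matrices of two admissible families differ by $O(\ep)$ in every entry other than the vertical one.
\end{lemma}

\begin{proof}
Use fixed coordinates on $M$, the first two of which are pulled back from $B$. Call an index vertical if it refers to one of the last two. Let $g$ and $g'$ be the two families, so that $g-g'=O(t^2)$ together with its derivatives. Each component of the $(0,4)$ curvature tensor of $g$ is a universal linear combination of second derivatives of components of $g$ and of terms
\begin{equation}\label{Eq:Quadratic}
  g^{\mu\nu}\,\Gamma_{ab,\mu}\,\Gamma_{cd,\nu},
\end{equation}
where the $\Gamma_{ab,\mu}$ are Christoffel symbols of the first kind.

The term $g_B$ contributes to $\Gamma_{ab,\mu}$ only if none of the three indices is vertical. So $\Gamma_{ab,\mu}$ is $O(1)$ in general, and $O(t)$ if $\mu$ is vertical. It changes by $O(t^2)$ when $g$ is replaced by $g'$. Block inversion and the identity $g^{-1}-g'^{-1}=g^{-1}(g'-g)g'^{-1}$ give the following bounds.
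\[
\begin{array}{c|ccc}
  \text{number of vertical indices among }\mu,\nu & 0 & 1 & 2\\ \hline
  g^{\mu\nu} & O(1) & O(1) & O(t^{-1})\\
  g^{\mu\nu}-g'^{\mu\nu} & O(t^2) & O(t) & O(1)
\end{array}
\]
In each of the three cases, \eqref{Eq:Quadratic} changes by $O(t^2)$. Hence, in our coordinates, the two curvature tensors differ by $O(t^2)=O(\ep^4)$. When they are evaluated on the frame \eqref{Eq:Frame}, each vertical argument contributes a factor $\ep^{-1}$. Only the vertical entry has four such arguments.
\end{proof}

\begin{lemma}\label{Lem:Gauss}
There is a constant $C_0$, depending only on $G$, with the following property. For every admissible family on $M$ and all sufficiently small $t$, the sectional curvature of each vertical plane is at most $C_0$ plus the intrinsic curvature of the fiber at that point.
\end{lemma}

\begin{proof}
In the coordinates of the previous proof, the normal plane to a fiber has an orthonormal basis $N_i=X_i+O(t)$. For vertical indices $a$ and $b$, the second fundamental form of the fiber has components
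\[
  \sum_\mu\Gamma_{ab,\mu}N_i^\mu=t\sum_\mu\Gamma^G_{ab,\mu}X_i^\mu+O(t^2),
\]
where the $\Gamma^G_{ab,\mu}$ are the symbols of the first kind formed from $G$. The metric on the fiber is $t\sigma+O(t^2)$. So the norm of the second fundamental form converges uniformly, as $t\to0$, to a function depending only on $G$. The lemma now follows from the Gauss equation and the compactness of $M$.
\end{proof}

\subsection*{The curvature matrix}

\begin{proposition}\label{Prop:Matrix}
For every admissible family, the curvature matrix, with $e_3\wedge e_4$ listed last, has the form
\[
  \begin{pmatrix} A & 0\\ 0 & k_t\end{pmatrix}+O(\ep),
\]
where $k_t$ is the vertical entry and $A$ is a symmetric $5\times5$ matrix with $A\le-(1-2\delta)I$.
\end{proposition}

\begin{proof}
By Lemma~\ref{Lem:Compare}, it is enough to check this near each point for one admissible family. Work in a neighborhood $U\times D$ as in Proposition~\ref{Prop:Smooth}, and set
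\[
  \Phi_t(b,z)=\big(\exp_b(t\eta(b,z)),\,z\big),\qquad
  g'_t=\Phi_t^*\big((1+tu)\,g_B+t\sigma\big).
\]
On a smaller neighborhood, $\Phi_t$ is an embedding for small $t$. By \eqref{Eq:Variation} and \eqref{Eq:Local}, the family $g'_t$ is admissible. Its curvature matrix is that of the warped product \eqref{Eq:Warped} in the frame $(\Phi_t)_*e_i$.

Measured in the warped product, this frame is within $O(\ep)$ of an orthonormal frame adapted to the splitting $TU\oplus TD$. Indeed, the $TD$--component of $(\Phi_t)_*X_i$ is bounded in coordinates, so it has length $O(\ep)$. The $TU$--component of $(\Phi_t)_*Y_i/\ep$ has length $O(t)/\ep=O(\ep)$.

If $\sigma$ is flat, all three blocks in \eqref{Eq:Blocks} are bounded. The change of frame then alters the matrix by $O(\ep)$.

If $\sigma$ is not flat, the third block may be unbounded. In this case, however, $\eta$ is a vector field on $U$. So the two factors are $G$--orthogonal and $\Phi_t$ is a product map. The frame $(\Phi_t)_*e_i$ then respects the splitting exactly, and the third block contributes only to the vertical entry.

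In both cases the first two blocks in \eqref{Eq:Blocks} give $A$, up to $O(\ep)$. The bound on $A$ follows from $\Hess_\sigma u\ge2(1-2\delta)\sigma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:IntroCurvature}]
Before smoothing, the fibers of $M$ were flat with all cone angles larger than $2\pi$. By Gauss--Bonnet, each of their components has genus at least two. Let $\phi\colon M\to\RR$ be the function for which $e^{2\phi}\sigma$ has curvature $-1$ on every fiber. It is the unique solution of the fiberwise equation
\[
  \Delta_\sigma\phi=K_\sigma+e^{2\phi}.
\]
The linearization $\Delta_\sigma-2e^{2\phi}$ is invertible, so $\phi$ is smooth on $M$ by the implicit function theorem.

Let $C_0$ be the constant of Lemma~\ref{Lem:Gauss}, and fix $C$ with $C\min_Me^{2\phi}\ge C_0+3$. Define
\[
  g_t=g_B+t\,e^{2Ct\phi}\,G.
\]
This family is admissible. The fibers carry the metric $te^{2Ct\phi}\sigma$, whose curvature is
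\[
  t^{-1}e^{-2Ct\phi}\big(K_\sigma-Ct\,\Delta_\sigma\phi\big)
  =t^{-1}e^{-2Ct\phi}\big((1-Ct)K_\sigma-Ct\,e^{2\phi}\big).
\]
Since $K_\sigma\le0$, this is at most $-C_0-2$ for small $t$. By Lemma~\ref{Lem:Gauss}, the vertical planes have sectional curvature at most $-2$. As $|e_3\wedge e_4|^2=1+O(\ep^2)$, we get $k_t\le-1$ for small $t$.

Proposition~\ref{Prop:Matrix} now shows that the curvature matrix of $g_t$ is at most $-(1-2\delta)I+O(\ep)$. The Gram matrix of the bivectors $e_i\wedge e_j$ is $I+O(\ep^2)$, and $M$ is compact. Hence the curvature operator of $g_t$ is at most $-1+3\delta$ everywhere, once $t$ is small enough.

The fibers have diameter $O(\ep)$, and $d\pi$ is $(1+O(\ep^2))$--bi-Lipschitz on their normal planes. Since $\delta$ was arbitrary, the theorem follows.
\end{proof}

\subsection*{The bundles and their monodromy}

\begin{proof}[Proof of Theorem~\ref{Thm:IntroMain}]
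Take the linear family of Section~\ref{Sec:Family}, with cone points $x_1(b),\dots,x_5(b)$ and $\infty$ over $b\in B$. The compact curves
\[
  y^2=\prod_{j=1}^5\big(x-x_j(b)\big)
\]
form a smooth oriented bundle $M\to B$ with fiber $\Sigma$ of genus two. It is a double cover of $B\times S^2$, branched along the six sections, and its cone angles are $8\pi/3$. Theorem~\ref{Thm:IntroCurvature} therefore settles the case $g=2$.

A branch section splits the fundamental group as $\pi_1(M)=\pi_1(\Sigma)\rtimes\pi_1(B)$. Given $g\ge3$, choose a subgroup $N<\pi_1(\Sigma)$ of index $g-1$. There are only finitely many subgroups of this index, so $N$ is normalized by a finite index subgroup $H<\pi_1(B)$. The finite cover of $M$ corresponding to $N\rtimes H$ fibers over a finite cover of $B$, with fiber of genus $g$. For small $t$, the lifted metrics have the required properties.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Cor:IntroBounded}]
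Since $M$ is closed and negatively curved, $\pi_1(M)$ is Gromov hyperbolic. Farb and Mosher \cite{FM} showed that if an extension of $\pi_1(S)$ is Gromov hyperbolic, then its monodromy has finite kernel and convex cocompact image. The latter means that the orbits are quasi-convex in the Teichm\"uller metric. As $\pi_1(B)$ is torsion-free, the monodromy is injective.

By quasi-convexity, the Teichm\"uller geodesics joining points of a given orbit all stay in one thick part of $\T$. By \cite{rafi}, their endpoints have uniformly bounded combinatorics. The main theorems of \cite{LRT} say that a Lipschitz geodesic whose endpoints are thick and have bounded combinatorics is cobounded and strongly contracting, with constants depending only on $S$ and these bounds. This gives the last assertion.
\end{proof}

\end{document}
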